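\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem*{dich}{Renormalization Dichotomy}
\newtheorem*{shad}{Unimodal Shadowing}
\newtheorem*{sharpn}{Sharpness}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\bfb}{\mathbf b}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\frA}{\mathfrak A}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
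\newcommand{\Id}{\operatorname{Id}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{H\'enon-like Renormalization without Regularity Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for the renormalizations of a dissipative disk diffeomorphism of bounded type to converge to the renormalization attractor of unimodal maps. Yang proved exponential convergence for $C^8$ maps all of whose returns are H\'enon-like and uniformly regular in the sense of Pesin theory. We assume only that the map is $C^r$ for some $r>2$, and that a single return has H\'enon form, with geometry bounded by a small power of its inverse Jacobian. Regularity and \emph{a priori} bounds become conclusions. The proof constructs one unimodal map whose renormalizations shadow those of the diffeomorphism super-exponentially fast. It also gives the exact asymptotics of the dependence on the second coordinate. A $C^\infty$ example shows that the condition is sharp up to the value of the power.
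\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Infinitely renormalizable unimodal maps with the same combinatorics look alike at small scales. For bounded type, the work of Sullivan \cite{Su}, McMullen \cite{Mc} and Lyubich \cite{L} explains this by showing that the rescaled return maps converge exponentially fast to a hyperbolic attractor. The theory was extended to maps of finite smoothness in \cite{dMP}, \cite{AMdM} and \cite{dFdMP}.

The same scaling laws are observed for the H\'enon maps $(x,y)\mapsto(x^2+a-by,x)$ with $0<b<1$. For very small Jacobian, they follow from the hyperbolicity of the 1D attractor: see Collet--Eckmann--Koch \cite{CEK}, Gambaudo--van Strien--Tresser \cite{GvST}, de Carvalho--Lyubich--Martens \cite{dCLM} and Hazard \cite{Ha}.

A non-perturbative theory has been developed by Crovisier--Lyubich--Pujals--Yang \cite{CLPY1,CLPY2} and Yang \cite{Y}. Its convergence theorem, \cite[Theorem A]{Y}, assumes that every return map is H\'enon-like and \emph{regular}. This means that, at all points and all intermediate times, vertical vectors contract forward and horizontal vectors expand backward at a nearly constant exponential rate, uniformly in the depth. Exponential convergence is proved for $C^8$ maps, with a loss of five derivatives. By \cite[Theorem B]{Y}, it is enough to check regularity at all depths up to a large finite one. To our knowledge, these are the strongest non-perturbative convergence results available.

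The goal of this paper is to remove the regularity assumption and to determine when convergence holds. We attach to the $n$th return map, of period $R_n$, a number $K_n\in[2,\infty]$ called its \emph{degeneracy}. It measures the $C^{2+\alpha}$-norm of the return and the flatness of its fold in the best available chart. It does not involve intermediate iterates. We describe the results informally here, and state them precisely in Section \ref{sec.main}.

\begin{dich}
Let $F$ be an infinitely renormalizable $C^r$ disk diffeomorphism of bounded type, with $r>2$ and $0<\Jac F\le\lambda<1$. For a constant $\delta>0$ independent of $F$, exactly one of the following holds.
\begin{enumerate}[i)]
\item We have $K_n\ge\lambda^{-\delta R_n}$ at every depth $n$.
\item The numbers $K_n$ are eventually bounded, all deep returns are H\'enon-like, and the renormalizations converge to the 1D attractor exponentially fast in $C^s$ for every $s<r$.
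\end{enumerate}
\end{dich}

The range $r>2$ is the natural one: already for $C^2$ interval maps, convergence can be arbitrarily slow \cite[Theorem 11.1]{CMMT}. The dichotomy comes from a comparison with one-dimensional dynamics that is much more accurate than exponential.

\begin{shad}
In case ii), there is a single unimodal map whose $n$th renormalization differs from that of $F$ by at most $b^{(1-o(1))R_n}$, where $b$ is the average Jacobian of $F$.
\end{shad}

From this we deduce that the returns are regular. We also obtain the universal asymptotic formula for the Jacobian of the renormalizations, which was proved in \cite{dCLM,Ha} for strongly dissipative analytic maps of stationary type. It shows that the shadowing rate is optimal.

One might hope that no quantitative condition is needed when all returns are H\'enon-like. This is false.

\begin{sharpn}
There is a $C^\infty$ H\'enon-like map of constant Jacobian $b$, all of whose returns are H\'enon-like, which belongs to case i) and satisfies $K_n=O(b^{-2R_n/3})$.
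\end{sharpn}

The proofs use neither Pesin theory nor the results of \cite{CLPY2,Y}. The 1D profiles of the renormalizations of $F$ form a very accurate pseudo-orbit of 1D renormalization. We turn it into a true orbit by correcting one unimodal map on smaller and smaller neighborhoods of its critical point. Bounds for this map then control the next 2D renormalization.

Several ingredients come from earlier work. Our charts are the horizontal diffeomorphisms of \cite{dCLM}. Separating periodic pieces by stable curves is an idea of Crovisier--Pujals \cite{CP}, also used in \cite[\S6]{Y}. A different reduction to one dimension, by projections, underlies \cite{CLPY2}. The 1D arguments follow Sullivan \cite{Su} and de Melo--Pinto \cite{dMP}.

We do not treat unbounded combinatorics, do not find the best $\delta$, and do not decide which maps of the H\'enon family belong to case ii).

\subsection{Notations and conventions}
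Throughout, $r>2$ is a real number, $0<\alpha<\min\{1,r-2\}$, and $\bfb\ge2$ is an integer. We write $\|\cdot\|_t$ for the $C^t$-norm, which is a H\"older norm if $t$ is not an integer. We put $\pi_h(x,y):=x$. Intervals are compact unless written otherwise. The letter $C$ denotes constants that may change from line to line. In Sections \ref{sec.1d}--\ref{sec.model} they depend only on $\bfb$ and on the smoothness exponents involved. Standard estimates in H\"older spaces are listed in Appendix \ref{sec.app}.

\section{Preliminaries}

\subsection{Unimodal maps}
A $C^2$ map $f:I\to I$ is \emph{unimodal} if it has a single critical point $c$, and $f''(c)\ne0$. Put $c_j:=f^j(c)$. For $K\ge2$, we say that $f$ is \emph{$K$-bounded in $C^t$} if
\[
K^{-1}\le|I|\le K,\qquad \|f\|_t\le K,\qquad |f'(x)|\ge|x-c|/K\quad\text{for }x\in I.
\]
It has \emph{margin} $\omega$ if $\dist(f(I),\partial I)\ge\omega$.

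For $R\ge2$, let $T$ be the interval with endpoints $c_R$ and $c_{2R}$, and let $T_i:=f^i(T)$. We call $R$ a \emph{period} of $f$ if $c$ and $c_{3R}$ lie in the interior of $T$, and $T_0,\dots,T_{R-1}$ are pairwise disjoint. Then $f^R(T)=T$. The corresponding \emph{renormalization} is $S\circ f^R\circ S^{-1}$, where $S$ is affine with $S(c)=0$ and $S(c_R)=1$.

\begin{rem}\label{rem.period}
Let $U\ni c$ be an interval such that $f^R(U)\subset U$ and $U,\dots,f^{R-1}(U)$ are pairwise disjoint. If a multiple of $R$ is a period, then so is $R$. Otherwise the points $c_{jR}$, $j\ge2$, would all lie weakly on one side of $c$.
\end{rem}

A sequence $1=R_0<R_1<\dots$ has \emph{$\bfb$-bounded type} if each $r_n:=R_{n+1}/R_n$ is an integer at most $\bfb$. The intervals for the period $R_n$ are denoted $T^n=T^n_0$ and $T^n_i$. We write $\frA_\bfb$ for Sullivan's attractor. It is a compact set of analytic maps of the form $h(x^2)$ on $[-1,1]$, on which renormalization acts as the full two-sided shift on the combinatorial types of period at most $\bfb$ \cite[Theorem 2.1]{dFdMP}.

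\subsection{H\'enon-like maps}
Let $D=I\times J$ with $I\subset J$. A map $G:D\to D$ has \emph{H\'enon form} if $G(x,y)=(g(x,y),x)$. It is \emph{H\'enon-like} if, in addition, it is a diffeomorphism onto $G(D)\Subset D$ and every $g(\cdot,y)$ is unimodal. For $p=(x,y)$, we write
\[
x_{-1}(p):=y,\qquad x_j(p):=\pi_h\circ G^j(p),\qquad\text{so that}\quad x_{j+1}=g(x_j,x_{j-1}).
\]

A map of H\'enon form is \emph{$K$-bounded} if $|J|\le K$, $\|g\|_{2+\alpha}\le K$, and for some $y_0\in J$ the \emph{profile} $g(\cdot,y_0)$ is a unimodal map that is $K$-bounded in $C^{2+\alpha}$. It has \emph{margin} $\omega$ if $\dist(g(D),\partial I)\ge\omega$. It is \emph{$\beta$-thin} if $|\partial_yg|\le\beta$. Note that $\Jac G=-\partial_yg$.

\subsection{Topological renormalization}
A \emph{tower} for a map $G$ is a nested sequence of continua $X^1\supset X^2\supset\dots$ such that $G^{R_n}(X^n)=X^n$ and the \emph{pieces} $X^n_i:=G^i(X^n)$, $i\in\mathbb Z/R_n$, are pairwise disjoint. All towers below have $\bfb$-bounded type. The \emph{limit set} $\Lambda_G:=\bigcap_n\bigcup_iX^n_i$ is compact and invariant, and contains no periodic point.

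Let $F:\Omega\to F(\Omega)\Subset\Omega$ be a diffeomorphism of a closed Jordan domain. It is \emph{infinitely renormalizable} if there are closed Jordan domains $\Omega=\Omega^0\supset\Omega^1\supset\dots$ such that $\Omega^n$ is \emph{$R_n$-periodic}: $F^{R_n}(\Omega^n)\Subset\Omega^n$, and $F^i(\Omega^n)\cap\Omega^n=\varnothing$ for $0<i<R_n$. The sets $X^n:=\bigcap_kF^{kR_n}(\Omega^n)$ then form a tower.

\subsection{Degeneracy of returns}
A \emph{$K$-bounded return of depth $n$} is a $C^r$-diffeomorphism $\Phi:\cU\to D$ from a quadrilateral $\cU\subset\Omega$ to a rectangle, with the following properties.
\begin{itemize}
\item The set $\cU$ contains a piece $X^{n+1}_i$, and $F^{R_n}(\cU)\Subset\cU$.
\item The map $\Phi\circ F^{R_n}\circ\Phi^{-1}$ has H\'enon form and is $K$-bounded.
\item We have $\sup|\Jac\Phi|\le K\inf|\Jac\Phi|$.
\end{itemize}
The \emph{degeneracy} $K_n$ is the infimum of the numbers $K\ge2$ for which such a return exists.

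\section{Statements of the Main Theorems}\label{sec.main}

In Theorems A--C, the map $F$ is an infinitely renormalizable $C^r$-diffeomorphism of $\bfb$-bounded type with $0<\Jac F\le\lambda<1$. It need not be H\'enon-like.

\subsection{Renormalization convergence}

\begin{thma}
There is $\delta=\delta(\bfb,\alpha)>0$ with the following property. Suppose that for some $n_0\ge0$, the map $F$ has a $K$-bounded return of depth $n_0$ with
\begin{equation}\label{eq.criterion}
K\le\lambda^{-\delta R_{n_0}}.
\end{equation}
Let $y$ be the second coordinate of its chart. Then the following hold for all large $n$.
\begin{enumerate}[i)]
\item There are nested $R_n$-periodic quadrilaterals $\cU^n$, shrinking to a point $v_0\in\Lambda_F$, such that
\[
\Phi_n:=(y\circ F^{R_n},y):\cU^n\to I_n\times J_n
\]
is a diffeomorphism conjugating $F^{R_n}$ to a H\'enon-like map $G_n=(g_n,x)$.
\item There are affine maps $S_n$ and a renormalization orbit $f^*_n\in\frA_\bfb$, with successive periods $r_n$, such that $\cR^n(F)=(\hat g_n,x):=(S_n\times S_n)\circ G_n\circ(S_n\times S_n)^{-1}$ satisfies
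\[
\|\hat g_n(x,y)-f_n^*(x)\|_s=O(\rho^n)\qquad\text{for every }s<r.
\]
Here $\rho=\rho(\bfb,r,s)<1$. The intervals $S_n(I_n)$ and $S_n(J_n)$ are $O(\rho^n)$-close to $[f_n^*(1),1]$.
\item We have $K_n=O(1)$.
\end{enumerate}
\end{thma}

By iii), condition \eqref{eq.criterion} is also necessary for the conclusion, and the dichotomy follows. In particular, the conclusion holds as soon as $\liminf R_n^{-1}\log K_n=0$.

\subsection{Unimodal shadowing}

\begin{thmb}
Under the hypothesis of Theorem A, we have $\sum_{i<R_n}\diam F^i(\cU^n)=O(\rho^n)$ for some $\rho<1$. Hence $\Lambda_F$ is a Cantor set of Hausdorff dimension less than $1$, with a unique invariant probability measure $\mu$. Let $b:=\exp\int\log\Jac F\,d\mu$ and $p_n:=R_n/R_{n_0}$.

There are a unimodal map $\phi$ and a chart $(\xi,y)$ near $v_0$, both of class $C^s$ for all $s<r$, such that the following hold for all $0\le s<r$ and $\epsilon>0$, and all large $n$.
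\begin{enumerate}[i)]
\item We have $\|g_n(x,y)-\phi^{p_n}(x)\|_s\le b^{(1-s/r-\epsilon)R_n}$.
\item We have $\Phi_n=(\phi^{p_n-1}\circ\xi_n,y)$, where $\|\xi_n-\xi\|_s\le b^{(1-s/r-\epsilon)R_n}$.
\item In the chart $(\xi,y)$, the set $\cU^n$ has height $\asymp|I_n|$ and width $\asymp|I_n|^2$. The ratios $|I_{n+1}|/|I_n|$ are bounded away from $0$ and $1$.
\end{enumerate}
\end{thmb}

\subsection{Universality and regularity}
Write $f_n^*(x)=h_n^*(x^2)$, and put
\[
u_n:=(h^*_n)'\circ(h^*_n)^{-1},\qquad a_n:=(u_n\circ f_n^*)/u_n.
\]
Let $E^h$ and $E^{v,n}$ be the horizontal and vertical directions of the chart $\Phi_n$.

\begin{thmc}
Under the hypothesis of Theorem A, the following hold.
\begin{enumerate}[i)]
\item For some $\rho<1$, we have
\[
\partial_y\hat g_n(x,y)=-b^{R_n}a_n(x)\,(1+O(\rho^n)),\qquad \|\partial_y\hat g_n\|_{r-1}\le b^{R_n}e^{o(R_n)}.
\]
\item The angle between $E^h$ and $E^{v,n}$ is bounded below. Uniformly in $n$, $p\in\cU^n$, $q\in F^{R_n}(\cU^n)$ and $1\le m\le R_n$, each of the numbers
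\[
\|DF^m|_{E^{v,n}_p}\|,\qquad \Jac_pF^m,\qquad \|DF^{-m}|_{E^h_q}\|^{-1},\qquad(\Jac_qF^{-m})^{-1}
\]
equals $b^me^{o(m)}$. Moreover, $E:=\ker d\xi(v_0)$ satisfies $\|DF^m|_E\|=b^me^{o(m)}$ and $\|DF^{-m}|_E\|=e^{o(m)}$.
\end{enumerate}
\end{thmc}

In the terminology of \cite{Y}, part ii) says that the returns are $(L_\epsilon,\epsilon,b)$-regular for every $\epsilon>0$, and that the orbit of $v_0$ is a regular critical orbit.

\subsection{Sharpness}

\begin{thmd}
There is an integer $N$ such that for every small $b>0$, there is a $C^\infty$ H\'enon-like map $F(x,y)=(g(x)-by,x)$, infinitely renormalizable with $R_n=N^n$, with the following properties.
\begin{enumerate}[i)]
\item Every return is H\'enon-like in the chart $(y\circ F^{R_n},y)$, and Theorem C ii) holds.
\item The rescaled returns are $b^{0.9R_n}$-close in $C^2$ to the renormalizations of a quartic polynomial $1-ax^4$.
\item The conclusion of Theorem A fails, and $b^{-\delta R_n}\le K_n\le Cb^{-2R_n/3}$ for all $n$.
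\end{enumerate}
\end{thmd}

\begin{rem}
By Theorem D, the hypothesis of \cite[Theorem A]{Y} should be read as including the non-degeneracy of the limiting tangency. This is the inequality $\kappa_F>0$ of \cite[Theorem 4.4]{Y}, which is used in the proof there. With this reading, the estimates of \cite[\S4, \S8 and Theorem E]{Y} give $\log K_n=o(R_n)$. So Theorem A applies to all the maps treated there.
\end{rem}

\section{A Priori Bounds for Unimodal Maps}\label{sec.1d}

We need two bounds on the geometry at depth $n$. One is exponential in $R_n$ but explicit in $K$. The other is exponential in $n$, with an unspecified dependence on $K$.

\begin{lem}\label{lem.crude}
Let $f$ be unimodal, with $|f'(x)|\le M\min\{1,|x-c|\}$ for some $M\ge2$. Let $R$ and $R'$ be periods such that $R'/R\ge4$ is an integer. Then the lengths of the intervals $T_i$ of period $R$, the distances between them, and the distances from $c$ and $c_{3R}$ to $\partial T$ are all at least $M^{-3R'}$.
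\end{lem}

\begin{proof}
The interval $T'$ of period $R'$ satisfies $|T'|=|f^{R'}(T')|\le M^{R'}|T'|^2$. So every $T'_i$ has length at least $\ell:=M^{-2R'}$. The interval $T$ contains the disjoint intervals $T'_0,T'_R,T'_{2R},T'_{3R}$, which contain $c,c_R,c_{2R},c_{3R}$ respectively. Since $\partial T=\{c_R,c_{2R}\}$, the points $c$ and $c_{3R}$ are at distance at least $\ell$ from $\partial T$.

Suppose that two of the intervals $T_i$ are at distance $d$. Iterating, we find $T_m\ne T$ within $M^Rd$ of an endpoint of $T$. Then $\ell\le\dist(c_{3R},T_m)\le M^{3R}d$.
\end{proof}

\begin{prop}\label{prop.bounds}
Let $\phi$ be $K$-bounded in $C^t$, $2<t<3$, with margin $1/K$ and with periods $R_1,\dots,R_{n+2}$ of $\bfb$-bounded type. There is $C_*=C_*(K,\bfb,t)$ such that the following hold for $R=R_n$, $T_i=T^n_i$ and
\[
L=L_n:=\min\{K^{CR_n},C_*^n\}\ge KR_n.
\]
\begin{enumerate}[i)]
\item We have $|T_i|\ge1/L$. The points $c$ and $c_{3R}$ are at distance at least $1/L$ from $\partial T$.
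\item The map $\phi^{R-1}$ sends an interval $V\supset T_1$ diffeomorphically onto the $1/L$-neighborhood of $T$. For $0\le j<R$ we have $1/L\le|(\phi^j)'|\le L$ on $V$, and the intervals $\phi^j(V)$ are at mutual distance at least $1/L$.
\item The maps $\phi^j|_{T_i}$, $1\le i\le i+j\le R$, have distortion at most $C_*$. Inside each $T^{n-1}_k$, the intervals of depth $n$ and the gaps between them have length at least $|T^{n-1}_k|/C_*$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume that $\phi$ has a minimum at $c$.

\step{Step 1: explicit bounds.} Lemma \ref{lem.crude} with $R'=R_{n+2}$ bounds all lengths and distances below by $\ell=K^{-CR}$. The ratio $|\phi'(x)|/|x-c|$ lies in $[1/K,K]$, and the $T_i$ are disjoint. So the oscillation of $\log|(\phi^{R-1})'|$ on $T_1$ is at most
\[
2R\log K+\sum_{i=1}^{R-1}\int_{T_i}\frac{dx}{|x-c|}\le2R\log K+2\log(K/\ell).
\]
At some point of $T_1$, this derivative has modulus $|T|/|T_1|\ge\ell/K$. Since $|\phi'|\le K$, we get $K^{-CR}\le|(\phi^j)'|\le K^R$ on $T_1$ for all $j<R$.

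\step{Step 2: real bounds.} We follow Sullivan's argument. Write $\phi=c_1+\psi^2$ with $\psi$ increasing. Taylor's formula gives
\begin{equation}\label{eq.psi}
|(\log\psi')'(x)|\le C_*|x-c|^{t-3},
\end{equation}
so $\log\psi'$ has bounded variation. The cross-ratio of intervals $J\subset U$ is $|U||J|/(|U_-||U_+|)$, where $U_\pm$ are the components of $U\setminus J$. Squaring expands cross-ratios. Hence on an interval $U$ that does not contain $c$ in its interior, $\phi$ multiplies cross-ratios by at least $\exp(-2\operatorname{Var}_U\log\psi')$.

We use the Koebe principle \cite[Theorem IV.1.2]{dMvS}: if a diffeomorphism $h$ on $U$ contracts cross-ratios by a bounded factor, and $|h(U_\pm)|/|h(J)|$ is bounded below, then $h|_J$ has bounded distortion. In this situation $|U_\pm|/|J|$ is also bounded below. We then say that $U$ gives \emph{space} around $J$.

Extend $\phi$, with bounds depending only on $K$, to a larger interval whose boundary is mapped into itself. Let $N_i$ be the convex hull of $T_i$ and its two neighbors in the cycle, using a boundary point in place of a missing neighbor. Every point lies in at most three of the $N_i$.

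For $1\le i<R$, some interval $U$ with $T_i\subset U\subset N_i$ is mapped monotonically by $\phi$ onto $N_{i+1}$. Indeed, each side of $N_i$, cut at $c$ if necessary, is mapped over another interval of the cycle or up to the boundary. So $N_k$ can be pulled back along $T_i,\dots,T_k$, for $1\le i\le k\le R$, with bounded contraction of cross-ratios.

If $T_k$ is the shortest interval, then $N_k$ gives space around it. Hence $N_1$ gives space around $T_1$. As $\psi$ is bi-Lipschitz, $\phi^{-1}(N_1)\subset N_0$ gives space around $T_0$. Pulling back $N_0$, we obtain the distortion bound in iii). The same holds at all lower depths.

It follows that $f:=\phi^{R_{n-1}}$ satisfies $|f'(x)|\le C_*|x-c|/|T^{n-1}|$ on $T^{n-1}$. Apply Lemma \ref{lem.crude} to $f$ rescaled to unit size, and transport the result to $T^{n-1}_k$ with bounded distortion. This proves iii). By induction on the depth, the lengths and distances of Step 1 are at least $C_*^{-n}$, and $C_*^{-n}\le|(\phi^j)'|\le C_*^n$ on $T_1$.

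\step{Step 3: extension.} Either step provides $M\ge KR$ such that all these lengths and distances are at least $1/M$, and $1/M\le|(\phi^j)'|\le M$ on $T_1$. Let $x$ be within $M^{-10}$ of $x'\in T_1$. We have $|\phi''/\phi'|\le K^2/|x-c|$. So by induction on $j<R$, we get $|\phi^j(x)-\phi^j(x')|\le2M^{-9}$, and the derivatives of $\phi^j$ at $x$ and $x'$ differ by a factor of at most $2$. Thus i) and ii) hold with $L=M^{12}$.
\end{proof}

\section{Combinatorial Structure of Thin Maps}\label{sec.comb}

\begin{prop}\label{prop.comb}
There is $A_0=A_0(\bfb)$ with the following property. Let $G$ be an $M$-bounded map of H\'enon form with margin $1/M$. Suppose that $G$ has a tower and is $\beta$-thin, where $0<\beta\le M^{-A_0}$. Then $R_1,R_2,R_3$ are periods of the profile $f$. Moreover, the tower can be indexed so that every $\pi_h(X^2_{jR_1})$ lies in the $\beta^{1/5}$-neighborhood of $T^1$.
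\end{prop}

\begin{proof}
Let $\eta:=\beta^{1/4}$ and $N:=3R_5$. A number is \emph{definite} if it is at least $M^{-C}$. For points or compact sets, $\approx$ means equality up to a distance $M^C\eta$. We choose $A_0$ last, so that these errors are smaller than all the definite numbers that occur.

By interpolation, $|\partial_xg(x,y)-f'(x)|\le M^C\beta^{1/2}$. For $m\le N$ we have $x_m\approx f^m(x_0)$. So the intervals $S^k_i:=\pi_h(X^k_i)$ satisfy $f^m(S_i^k)\approx S^k_{i+m}$.

\step{Step 1: some $p_*\in\Lambda_G$ satisfies $|x_0(p_*)-c|\le\eta$.} Otherwise, for some $k$, every $S^k_i$ avoids $[c-\eta,c+\eta]$. Take distinct points $p,q\in X^k_0$ and full orbits through them in the cycle of pieces. The differences $\Delta_m:=x_m(p)-x_m(q)$, $m\in\mathbb Z$, satisfy
\[
\Delta_{m+1}=a_m\Delta_m+e_m\Delta_{m-1},\qquad|a_m|\ge2\gamma,\qquad|e_m|\le\gamma^2/2,
\]
where $\gamma:=\eta/4M$. The sign of $a_m$ depends only on $m$ modulo $R_k$.

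If $|\Delta_m|\ge\gamma|\Delta_{m-1}|$, then the same holds at time $m+1$, and $\Delta_{m+1}$ has the sign of $a_m\Delta_m$. If this inequality failed once, it would fail at all earlier times, and $\Delta_m$ would be unbounded. So it always holds. Hence $\pi_h$ is injective on $X_0^k$ and conjugates $G^{2R_k}$ to an increasing interval map. Then every orbit in $X^k_0$ converges to a periodic orbit. This is impossible for points of $\Lambda_G$.

Index the tower so that $p_*\in X^k_0$ for all $k$.

\step{Step 2: there is a definite $\ell$ such that $|c_m-c|\ge\ell$ for $1\le m\le N$.} Let $Z:=\{p\in D:|x_0(p)-c|\le2\ell\}$. On $Z$ we have $|dx_j|\le M^C(\ell+\beta^{1/2})$ for $1\le j\le2N$. Suppose that $|c_m-c|<\ell$, where $\ell$ is a small enough definite number. Then $G^m(Z)\subset Z$, and $G^{2m}$ is a contraction of $Z$. So the orbit of $p_*\in Z$ converges to a periodic orbit, a contradiction.

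\step{Step 3: stable curves.} Let $G^m(q)=q$ with $m\le N$. By Step 2, the points $x_j(q)$ are at a definite distance from $c$. So $|\partial_xg|$ is at least a definite number $a$ on definite vertical strips around them.

Fix $x_{-1}=y\in J$, and consider sequences $(x_j)_{j\ge0}$ with $|x_j-x_j(q)|\le M\beta^{(j+1)/2}$. Replace each $x_j$ by the solution $x$ of $g(x,x_{j-1})=x_{j+1}$ near $x_j(q)$. This maps the set of such sequences into itself, and contracts the corresponding weighted norm by the factor $2\beta^{1/2}/a$. The fixed point is an orbit, and it depends continuously on $y$.

We obtain a continuous graph $\{(w(y),y):y\in J\}$ with $w\approx x_0(q)$, all of whose points are forward asymptotic to the orbit of $q$. It separates $D$. It meets at most one piece of each depth, because orbits in different pieces stay apart.

\step{Step 4: for $k\le5$ and $i\ne0$, the distance from $S^k_i$ to $c$ is definite.} Let $R:=R_k$, and assume that $f$ has a minimum at $c$. Suppose that the distance is less than a small definite $\epsilon$. Then the left endpoints of $S^k_1$ and $S^k_{i+1}$ are within $M^C\epsilon$ of $c_1$. Let $S$ be the one of these two intervals with the smaller right endpoint.

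Since $f^R(S)\approx S$, some $z\in S$ satisfies $f^R(z)\le c_1+M^C\epsilon$. By Step 2, we have $f^R(c_1)=f(c_R)\ge c_1+\ell^2/2M$. Also $f^R$ is $M^R$-Lipschitz. So if $\epsilon$ is small enough, there is a definite $d$, independent of $\epsilon$, such that $c_1+d<z-d$ and
\[
f^R(x)-x>d\ \text{ at }x=c_1+d,\qquad f^R(x)-x<-d\ \text{ at }x=z-d.
\]
By the Poincar\'e--Miranda theorem, $G^R$ has a fixed point in $[c_1+d,z-d]\times J$. If $M^C\epsilon<d/2$, then each of the continua $X^k_1$ and $X^k_{i+1}$ has points on both sides of its stable curve. This contradicts Step 3.

\step{Step 5: the invariant interval.} Let $k\le4$, $R:=R_k$ and $h:=f^R$. By Step 4, $c$ is the only turning point of $h$ on a definite neighborhood of $S^k_0$. By symmetry, assume that it is a minimum. Let $Z_j:=S^{k+1}_{jR}$, and let $[z_-,z_+]$ be the convex hull of $\bigcup_jZ_j$. We have $h(Z_j)\approx Z_{j+1}$ and $\dist(c,Z_0)\le\eta$. Therefore
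\[
z_-\approx c_R,\qquad z_+\ge c-\eta,\qquad z_+\approx\max\{h(z_-),h(z_+)\}.
\]
By Step 2, $c_R<c$.

Suppose that $|h(z_+)-z_+|<\epsilon$, with $\epsilon$ definite. Then $z_+$ is within $M^C\epsilon$ of every $Z_j$. The interval $Z_1$ is then close to both $c_R$ and $z_+$, so it comes within $M^C\epsilon$ of $c$. For small $\epsilon$, this contradicts Step 4. Thus $z_+-h(z_+)$ is definite, and $z_+\approx h(z_-)\approx c_{2R}$. Using Step 2 again, we get
\[
c_R<c<c_{2R},\qquad c_R<c_{3R}<c_{2R}.
\]
So $T=[c_R,c_{2R}]\approx[z_-,z_+]$ satisfies $h(T)=T$, and $c\notin T_i$ for $0<i<R$. The case $k=1$ gives the last assertion of the proposition.

\step{Step 6: disjointness.} Let $k\le3$. If two of the $T_i$ meet, then $T$ meets some $T_m$ with $0<m<R$. An inclusion $T_m\subset T$ would give $T=f^{mR}(T)\subset T_m$, whereas $c\notin T_m$. So $T_m$ contains an endpoint of $T$, and hence all $c_{jR}$ with $j\ge2$. By Step 5 at depth $k+1$, two of these points lie on opposite sides of $c$. Then $c\in T_m$, a contradiction.
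\end{proof}

\section{Construction of the Unimodal Model}\label{sec.model}

\subsection{Set-up}
Let $G=(g,x)$ be the return in Theorem A. It is $K$-bounded and $K^{1-1/\delta}$-thin, and it has a tower. We relabel depths so that $n_0=0$. Thus, until Section \ref{sec.example}, $R_n$ denotes the periods of $G$.

We first create a margin. By interpolation, $g(x,y)-g(x,y_0)$ has $C^1$-norm at most $K^{C-1/(2\delta)}$. Extend this function and the profile by Seeley's operator \cite{Se} to an $\omega$-neighborhood of $D$, where $\omega=K^{-C}$ is so small that the profile remains $K^C$-bounded. Then post-compose $g$ with a diffeomorphism of $\mathbb R$ that fixes $I$ pointwise and maps the range of $g$ into the $\omega/2$-neighborhood of $I$. The new map agrees with the old one on the original rectangle, which contains $\Lambda_G$ in its interior. It need not be injective.

After replacing $K$ by a power, we may therefore assume that $K\ge10$, and that $G$ is $K$-bounded, has margin $1/K$, and is $\beta$-thin with $\beta=K^{-A}$. By the choice of $\delta$, the exponent $A$ can be as large as we wish.

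Let $\cM$ be the set of unimodal maps of $I$ that are $K^2$-bounded in $C^{2+\alpha/2}$ with margin $K^{-2}$. Let $L_n$ be given by Proposition \ref{prop.bounds} for this class, and put
\[
P_n:=KL_1\cdots L_n,\qquad\omega_n:=P_n^{-10}.
\]
We write $Q_n$ for any sequence that satisfies
\[
1\le Q_n\le\min\{K^{CR_n},\exp(C_*(n+1)^C)\},
\]
where $C_*$ may depend on $K$. This class contains $P_n$. It is closed under fixed powers, bounded shifts of $n$, and cumulative products, since $R_0+\dots+R_n\le2R_n$. A quantity is \emph{negligible} if it is at most $Q_n\beta^{\theta R_n}$ for some $\theta=\theta(\alpha)>0$. We choose $A$ last. Then the finitely many negligible sequences below are smaller than the required sequences $1/Q_n$, for all $n\ge0$ at once.

\subsection{The induction}
We construct nested intervals $I_n$, nested strips $\cB^n\subset D$, maps $\phi_n\in\cM$, and diffeomorphisms $H_n$ defined on intervals $V_n$, with $H_n(V_n)\supset I_n$. They will satisfy the following.
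\begin{enumerate}[(a)]
\item The map $\Phi_n:=(x_{R_n-1},y)$ is a diffeomorphism $\cB^n\to I_n\times J$. Every point of $\cB^n$ first returns to $\cB^n$ at time $R_n$, and $\cB^n$ contains a piece of depth $n+1$. Thus $G_n:=\Phi_n\circ G^{R_n}\circ\Phi_n^{-1}=(g_n,x)$ has H\'enon form and has a tower.
\item The critical point of $\phi_n$ lies in $I_n$. For $k\le n$, we have $\phi_n(I_k)\subset V_k$ and $\phi_n^{R_k-1}|_{V_k}=H_k$. The intervals $\phi_n^j(V_k)$, $0\le j<R_k$, are pairwise disjoint, and $\phi_n^{R_k}:I_k\to I_k$ has margin $\omega_k/2$.
\item The profile $f_n:=g_n(\cdot,y_0)$ equals $\phi_n^{R_n}$ on $I_n$.
\end{enumerate}
We start with $I_0=V_0=I$, $\cB^0=D$, $H_0=\Id$ and $\phi_0=g(\cdot,y_0)$. Put
\[
\beta_n:=\sup|\partial_yg_n|,\qquad N_n(t):=\|g_n\|_t+\|\phi_n\|_t+\|H_n\|_t.
\]
The step from $n$ to $n+1$ produces a map $\Theta_n$ with $\Phi_{n+1}=\Theta_n\circ\Phi_n$, together with the estimates
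\begin{gather}
L_{n+1}^{-1}\le|H_{n+1}'|\le L_{n+1},\qquad\|\Theta_n^{\pm1}\|_1\le P_{n+1}^C,\label{eq.e1}\\
\|\Theta_n^{\pm1}\|_t+N_{n+1}(t)\le P_{n+1}^CN_n(t)\qquad(2\le t\le r),\label{eq.e2}\\
\|\phi_{n+1}-\phi_n\|_0\le P_{n+1}^C\beta_n.\label{eq.e3}
\end{gather}
The exponents $C$ here come only from Proposition \ref{prop.bounds} and Appendix \ref{sec.app}, so they do not grow with $n$.

Assume that the construction has reached depth $n$. The earlier instances of \eqref{eq.e1} and \eqref{eq.e2} give $N_n(2+\alpha)\le Q_n$ and $\|D\Phi_n^{\pm1}\|\le Q_n$. Since $\Jac G_n=-\partial_yg_n$, we get
\begin{equation}\label{eq.thin}
\beta_n\le Q_n\sup_{\cB^n}|\Jac G^{R_n}|\le Q_n\beta^{R_n}.
\end{equation}
By interpolation, $\|g_n(\cdot,y)-f_n\|_2$ is negligible. Since $f_n=H_n\circ\phi_n$, it follows that $\|G_n\|_1\le P_n^C$, and that $G_n$ is $Q_n$-bounded with margin $1/Q_n$.

\step{Step 1: the intervals.} By Proposition \ref{prop.comb} for $G_n$ and by (b), the numbers $R_{n+1}$, $R_{n+2}$, $R_{n+3}$ are periods of $\phi_n$. By Remark \ref{rem.period}, so are $R_1,\dots,R_n$. Hence Proposition \ref{prop.bounds} applies to $\phi_n$ at depth $n+1$.

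Write $R=R_{n+1}$, $L=L_{n+1}$ and $\omega=\omega_{n+1}$. To fix notation, assume that $T=[c_R,c_{2R}]$. For $1\le\tau\le3$, let
\[
I_{n+1}(\tau):=[c_R-\tau\omega,\ c_{2R}+\tau L^3\omega],\qquad I_{n+1}:=I_{n+1}(1).
\]
On these intervals $|(\phi_n^R)'|\le L^2$, and $c_{3R}\le c_{2R}-1/L$. So $\phi_n^R$ maps each $I_{n+1}(\tau)$ into itself with margin $\omega$.

Let $H_{n+1}:V_{n+1}\to I_{n+1}(3)$ be the restriction of the diffeomorphism $\phi_n^{R-1}|_V$. The interval $W:=\phi_n^{R_n-1}(V_{n+1})$ lies within $3L^5\omega<\omega_n/4$ of $T_{R_n}\subset f_n(I_n)$. Hence $W\Subset I_n$ and $V_{n+1}\subset V_n$, and
\begin{equation}\label{eq.H}
H_{n+1}=f_n^{r_n-1}\circ H_n.
\end{equation}
The map $f_n^{r_n-1}:W\to I_{n+1}(3)\subset I_n$ is a diffeomorphism with derivative at least $L^{-2}$ in modulus. The intervals $f_n^j(W)$, $0\le j<r_n$, are at mutual distance at least $1/L$.

\step{Step 2: the chart.} On $W\times J$, define
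\[
\Theta_n(x,y):=(\pi_h\circ G_n^{r_n-1}(x,y),\,y).
\]
For each $y$, its first coordinate is $P_{n+1}^C\beta_n$-close to $f_n^{r_n-1}$ in $C^0$, and negligibly close in $C^1$. So $\Theta_n$ is a diffeomorphism whose image contains $I_{n+1}(2)\times J$, and \eqref{eq.e1} holds. On this rectangle, define
\[
g_{n+1}:=\pi_h\circ G_n^{2r_n-1}\circ\Theta_n^{-1}.
\]
The horizontal coordinates along a $G_n$-orbit form a $K\beta_n$-pseudo-orbit of $f_n$. Hence
\begin{equation}\label{eq.pseudo}
|g_{n+1}(x,y)-\phi_n^R(x)|\le P_{n+1}^C\beta_n.
\end{equation}
For the same reason, $G_n^{r_n}\circ\Theta_n^{-1}(x,y)$ has horizontal coordinate negligibly close to $f_n(x)$, so it lies in $W\times J$. Its image under $\Theta_n$ is $(g_{n+1}(x,y),x)$.

Let $\cB^{n+1}:=(\Theta_n\circ\Phi_n)^{-1}(I_{n+1}\times J)$. By \eqref{eq.pseudo} and Step 1, its points first return at time $R_{n+1}$. The last assertion of Proposition \ref{prop.comb} shows that $\Theta_n$ maps the piece $X^2_1$ of the tower of $G_n$ into $I_{n+1}\times J$. This proves (a).

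\step{Step 3: the correction.} Let $\chi$ be a cutoff function that equals $1$ on $I_{n+1}$, is supported in the interior of $I_{n+1}(2)$, and satisfies $\|\chi\|_t\le P_{n+1}^C$. Define
\begin{equation}\label{eq.correct}
\phi_{n+1}:=\phi_n+\chi\cdot\big(H_{n+1}^{-1}\circ g_{n+1}(\cdot,y_0)-\phi_n\big).
\end{equation}
Since $\phi_n=H_{n+1}^{-1}\circ\phi_n^R$ on the support of $\chi$, estimate \eqref{eq.e3} follows from \eqref{eq.pseudo}. The maps $\Theta_n^{\pm1}$, $g_{n+1}$, $H_{n+1}$ and $\phi_{n+1}$ are obtained from $g_n$, $H_n$, $\phi_n$ and $\chi$ by a bounded number of operations. All maps and inverses involved have $C^1$-norm at most $P_{n+1}^C$. So \eqref{eq.tame} gives \eqref{eq.e2}.

By interpolation, $\|\phi_{n+1}-\phi_n\|_{2+\alpha/2}$ is negligible. Summing over the depths and using Lemma \ref{lem.perturb}, we see that $\phi_{n+1}\in\cM$, and that its critical point lies in $I_{n+1}$.

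For each $k\le n+1$, the correction is supported in $H_k(V_k)$. This interval is disjoint from $\phi_n^j(V_k)$ for $j\le R_k-2$. Therefore these intervals and the map $H_k$ are unchanged. Property (c) now follows from \eqref{eq.correct}. Finally, on $I_k$ the map $H_k\circ\phi_{n+1}$ differs from $H_k\circ\phi_{k-1}$, which has margin $\omega_k$, by at most $L_k\sum_{j\ge k-1}P_{j+1}^C\beta_j<\omega_k/2$. This proves (b) and completes the induction.

\subsection{Passing to the limit}
From now on $G$ is fixed, constants may depend on it, and $Q_n$ denotes any sequence of size $\exp(O((n+1)^C))$. In particular, $Q_n=e^{o(R_n)}$.

By \eqref{eq.e2}, $N_n(r)\le Q_n$. Interpolating with \eqref{eq.e3} and \eqref{eq.thin}, we see that $\phi_n$ converges in every $C^s$, $s<r$, to a map $\phi\in\cM$. The bounds of Proposition \ref{prop.bounds} pass to the limit, so every $R_n$ is a period of $\phi$. Moreover, $\phi^{R_n}=H_n\circ\phi$ on $I_n$. From now on, $c$ and $T^n_i$ refer to $\phi$. Since $P_n\ge2^{n^2/2}$, there is $\gamma>0$ such that
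\begin{equation}\label{eq.core}
T^n\subset I_n\subset I_n(3)\subset\text{the $O(e^{-\gamma n^2})$-neighborhood of }T^n.
\end{equation}

To compare the charts, use the cutoff $\chi$ of Step 3 to define
\[
\eta_n:=\Big[(\chi\circ\pi_h\circ\Theta_n)\cdot\big(H_{n+1}^{-1}\circ\pi_h\circ\Theta_n-H_n^{-1}\circ\pi_h\big)\Big]\circ\Theta_{n-1}\circ\dots\circ\Theta_0,
\]
extended by zero to $D$. By \eqref{eq.H} and Step 2, we have $\|\eta_n\|_0\le P_{n+1}^C\beta_n$. Applying \eqref{eq.tame} to one $\Theta_k$ at a time gives $\|\eta_n\|_r\le Q_n$. The same argument in $C^{2+\alpha}$ shows that $\|\eta_n\|_2$ is negligible.

So the functions $\xi_n:=x+\eta_0+\dots+\eta_{n-1}$ converge in every $C^s$, $s<r$, to a function $\xi$, and $\|\xi_n-x\|_2\le1/2$. On $\cB^n$ the sum telescopes, which gives
\begin{equation}\label{eq.chart}
\Phi_n=(H_n\circ\xi_n,\,y).
\end{equation}

Suppose that $\beta_n\le Q_n\sigma^{R_n}$ for some $\sigma<1$. By \eqref{eq.thin}, this holds with $\sigma=\beta$. Then $g_n-H_n\circ\phi$ and $\xi_n-\xi$ have $C^0$-norm at most $Q_n\sigma^{R_n}$, and $C^t$-norm at most $Q_n$ for every $t<r$. By interpolation, for large $n$,
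\begin{equation}\label{eq.shadow}
\|g_n(x,y)-\phi^{R_n}(x)\|_s+\|\xi_n-\xi\|_s\le\sigma^{(1-s/r-\epsilon)R_n}.
\end{equation}

\section{Exponentially Small Pieces}\label{sec.pieces}

Put $J_n:=I_n(2)$ and $\cU^n:=\Phi_n^{-1}(I_n\times J_n)$. These sets are nested, and $G^{R_n}(\cB^n)\Subset\cU^n$. In particular, $\cU^n$ contains a piece of depth $n+1$.

\begin{lem}\label{lem.growth}
If $p\in\cB^k$ and $0\le i\le i+j\le R_k$, then $\|D_{G^i(p)}G^j\|\le Q_k$.
\end{lem}

\begin{proof}
Split $[i,i+j]$ into blocks, at most $2\bfb$ of each length $R_l$, so that a block of length $R_l$ starts at a multiple of $R_l$. At that time the orbit is in $\cB^l$, where $G^{R_l}=\Phi_l^{-1}\circ G_l\circ\Phi_l$ has derivative at most $Q_l$.
\end{proof}

\begin{prop}\label{prop.diam}
There is $\rho<1$ such that $\sum_{i<R_n}\diam G^i(\cU^n)=O(\rho^n)$.
\end{prop}

\begin{proof}
As in \cite[\S12]{Y}, we work at an intermediate depth. Let $m$ be the least integer with $R_m\ge n^2$. Then $m=O(\log n)$, so $R_mQ_m=e^{o(n)}$.

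For $p\in\cU^n$, let $z_l:=x_{lR_m-1}(p)$. Then $\Phi_m\circ G^{lR_m}(p)=(z_{l+1},z_l)$. We use \eqref{eq.core}--\eqref{eq.shadow}, decreasing $\gamma$ as needed. The points $z_0$ and $z_1=H_m(\xi_m(p))$ are within $O(e^{-\gamma n^2})$ of $T^n$ and $T^n_{R_m}$ respectively. Also $z_{l+1}=\phi^{R_m}(z_l)+O(e^{-\gamma n^2})$ for $l\ge1$.

By Proposition \ref{prop.bounds} ii), errors are amplified by at most $L_n^2=e^{O(n)}$ along the cycle, as long as they stay below $L_n^{-3}$. By induction, $z_l$ is within $O(e^{-\gamma n^2})$ of $T^n_{lR_m}$ for all $l\le R_n/R_m$. By Lemma \ref{lem.growth}, the maps $G^j\circ\Phi_m^{-1}$, $j<R_m$, are $Q_m$-Lipschitz. So the sum is at most
\[
R_mQ_m\Big(2\sum_i|T^n_i|+O(R_ne^{-\gamma n^2})\Big).
\]
By Proposition \ref{prop.bounds} iii), $\sum_i|T^n_i|$ decays exponentially.
\end{proof}

\begin{proof}[Proof of Theorem A i) and Theorem B]
Each $G^i(\cU^n)$ meets $\Lambda_G$. So for large $n$, these sets lie in the original rectangle, where $G$ is conjugate to the given return of $F$. The $\cU^n$ shrink to a point $v_0\in\Lambda_G$, and $y(v_0)=c$. They eventually lie in an iterate of the periodic domain of depth $n_0$, so they are periodic for $F$ with the stated periods. By \eqref{eq.shadow} and Lemma \ref{lem.perturb}, every $g_n(\cdot,y)$ is unimodal. This proves Theorem A i).

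Since the pieces shrink, $G|_{\Lambda_G}$ is an odometer, and hence is uniquely ergodic. There are at most $\bfb^n$ pieces of depth $n$, so Proposition \ref{prop.diam} and H\"older's inequality give $\dim_H\Lambda_G<1$.

With our relabeling, $b$ is the average Jacobian of $G$. The function $\log\Jac G$ is Lipschitz near $\Lambda_G$, and each $G^i(\cU^n)$ has measure $1/R_n$. Thus
\begin{equation}\label{eq.jac}
\Jac G^{R_n}=b^{R_n}(1+O(\rho^n))\quad\text{on }\cU^n.
\end{equation}
An orbit starting in $\cB^n$ is in $\cU^k$ at the times $R_k,2R_k,\dots$, for every $k\le n$. Applying \eqref{eq.jac} between the times $R_k$ and $R_{k+1}$, we get $|\Jac G^{R_n}|=O(b^{R_n})$ on $\cB^n$. By \eqref{eq.thin}, we may take $\sigma=b$ in \eqref{eq.shadow}. Together with \eqref{eq.chart}, this proves Theorem B i) and ii). Part iii) follows from \eqref{eq.core}, the relation $|T^n_1|\asymp|T^n|^2$, and Proposition \ref{prop.bounds}.
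\end{proof}

\section{Renormalization Convergence}\label{sec.conv}

\subsection{For unimodal maps}
The map $\phi$ is not even, and it may be only slightly smoother than $C^2$. We reduce to the following two facts about even maps of $[-1,1]$ of $\bfb$-bounded type. Here $\cR$ denotes renormalization with the least period.
\begin{enumerate}[(R1)]
\item Let $f_j=h_j(x^2)$, $j\in\mathbb Z$, satisfy $f_{j+1}=\cR f_j$ and $\sup_j\|h_j^{\pm1}\|_2<\infty$. Then $f_0$ is the element of $\frA_\bfb$ with the same two-sided combinatorics.
\item There are an iterate $\cT$ of $\cR$ and constants $\epsilon_0>0$ and $\theta_0<1$ with the following property. Let $f^*\in\frA_\bfb$, and let $f$ be even with $\|\cT^if-\cT^if^*\|_3<\epsilon_0$ for $0\le i\le k$. Then $f$ is $C\theta_0^k$-close in $C^3$ to an even map $\tilde f$ such that $\|\cT^i\tilde f-\cT^if^*\|_3\le C\theta_0^i$ for all $i\ge0$.
\end{enumerate}
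Fact (R2) is \cite[Theorem 2.5]{dFdMP}, applied to items (ii) and (iii) of Theorem 2.3 there. For (R1), apply \cite[Lemma 2]{dMP}, whose constants depend only on $\bfb$ and $\|h_j\|_2$, to the maps in the distant past. It shows that $f_{-m}$ is a uniform limit of quadratic-like maps with the same combinatorics and with modulus bounded below. By McMullen's theorem \cite[Theorem 2.2]{dFdMP}, their $m$th renormalizations are exponentially close to the stated element of $\frA_\bfb$. Now let $m\to\infty$.

Let $\hat f_n:=S_n\circ\phi^{R_n}\circ S_n^{-1}$ on $S_n(I_n)$, where $S_n(c)=0$ and $S_n(c_{R_n})=1$.

\begin{prop}\label{prop.1dconv}
There is a renormalization orbit $f_n^*\in\frA_\bfb$ such that $\|\hat f_n-f_n^*\|_s=O(\rho^n)$ for every $s<r$, where $\rho=\rho(\bfb,r,s)<1$.
\end{prop}

\begin{proof}
After inserting intermediate periods, we may assume that the $R_n$ are all the periods of $\phi$.

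\step{Step 1: smooth bounds.} For $0<i<R_n$, let $d_i:=|T^n_i|/\dist(T^n_i,c)$. By Proposition \ref{prop.bounds} iii), there is $\theta<1$ such that the intervals contained in $T^k\setminus T^{k+1}$ contribute $O(\theta^{n-k})$ to $\sum_id_i$. So this sum is bounded.

Let $\zeta_i$ be $\phi|_{T^n_i}$, rescaled to an increasing map of $[0,1]$ onto itself. Then $\|\zeta_i-\Id\|_t=O(d_i)$ for $t<r$. The compositions $w_i:=\zeta_i\circ\dots\circ\zeta_1$ are bounded in $C^1$. So, as in \cite{AMdM}, estimate \eqref{eq.tame} gives
\[
\|w_i\|_t\le(1+Cd_i)\|w_{i-1}\|_t+Cd_i.
\]
Hence the rescaled maps $H_n$ are bounded in $C^t$, and so are the $\hat f_n$. By \eqref{eq.core}, enlarging $T^n_i$ to $\phi^{i-1}(V_n)$ does not affect this argument. By interpolation, it now suffices to prove exponential convergence in $C^0$ on $S_n(T^n)=[\hat f_n(1),1]$.

\step{Step 2: even approximations.} Write $\phi=c_1\pm\psi^2$. In the composition $H_n|_{T^n_1}$, replace each $\psi|_{T^n_i}$ by the affine map with the same endpoint values. After rescaling, we get a decreasing diffeomorphism $h_n:[0,1]\to[\hat f_n(1),1]$. By the argument of Step 1, $h_n^{\pm1}$ is bounded in every $C^k$.

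By \eqref{eq.psi} and the exponential decay of $\sum_i|T^n_i|$, the sum of the oscillations of $\log\psi'$ on the $T_i^n$, including $i=0$, is exponentially small. So $\hat f_n$ is almost even, and $\hat f_n(1)>-1$ for large $n$, because $c_{3R_n}$ is well inside $T^n$. The even map $E_n(x):=h_n(x^2)$ then satisfies, for some $\theta<1$,
\begin{equation}\label{eq.En}
\|E_n-\hat f_n\|_0=O(\theta^n),\qquad\|\cR E_n-E_{n+1}\|_0=O(\theta^n).
\end{equation}
The second bound follows from the first, since the operation $f\mapsto f^{r_n}(f^{r_n}(0)x)/f^{r_n}(0)$ is $C^0$-Lipschitz at maps with bounded derivative and with $|f^{r_n}(0)|$ bounded below.

Let $f_n^*$ be an orbit in $\frA_\bfb$ with the combinatorics of $\phi$. By \eqref{eq.En} and bounded geometry, every limit of the shifted sequences $(E_{n+j})_j$ satisfies the hypothesis of (R1). Thus $\|E_n-f_n^*\|_3\to0$.

\step{Step 3: the rate.} Let $\kappa>0$ be small. By induction on $i\le\kappa n$, using \eqref{eq.En} and \eqref{eq.tame}, we have
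\[
\|\cR^iE_n-E_{n+i}\|_0=O(C^i\theta^n),\qquad\|\cR^iE_n\|_4=O(C^i).
\]
Indeed, by interpolation these bounds keep $\cR^iE_n$ within $o(1)$ of $f^*_{n+i}$ in $C^3$, which allows the induction to continue.

By (R2), $E_n$ is $O(\theta_1^n)$-close to a map $\tilde f$ whose renormalizations approach those of $f_n^*$ at a rate $\theta_2$, where $\theta_1,\theta_2<1$. For $i\le\kappa n$, we obtain
\[
\|E_{n+i}-f^*_{n+i}\|_0=O(C^i\theta^n+C^i\theta_1^n+\theta_2^i).
\]
Taking $i$ to be a small fixed fraction of $n+i$ gives exponential convergence.

In particular, the deep renormalizations of $\phi$ satisfy bounds that depend only on $\bfb$ and $r$. If we repeat the proof starting from one of them, all rates depend only on $\bfb$, $r$ and $s$.
\end{proof}

\subsection{For H\'enon-like maps}

\begin{proof}[Proof of Theorem A ii) and iii)]
Rescaling by $S_n$ changes $C^s$-norms by a factor $e^{O(n)}$. So ii) follows from \eqref{eq.core}, \eqref{eq.shadow} and Proposition \ref{prop.1dconv}. Taking $s=2+\alpha$, we see that $\cR^n(F)$ is $O(1)$-bounded. By \eqref{eq.chart},
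\begin{equation}\label{eq.jacchart}
\Jac\Phi_n=(H_n'\circ\xi_n)\cdot\partial_x\xi_n,
\end{equation}
which has bounded distortion on $\cU^n$. This proves iii).
\end{proof}

\section{Universality and Regularity}\label{sec.univ}

\begin{proof}[Proof of Theorem C i)]
Let $w$ denote $\Jac\Phi_n$ as a function of the rescaled coordinates. Then
\begin{equation}\label{eq.coboundary}
-\partial_y\hat g_n=\Jac G^{R_n}\cdot\frac{w\circ\cR^n(F)}{w}.
\end{equation}
On $\cU^n$ we have $\partial_x\xi_n=\partial_x\xi(v_0)+O(\rho^n)$. By \eqref{eq.jac} and \eqref{eq.jacchart}, it remains to find $U_n:=H_n'\circ H_n^{-1}\circ S_n^{-1}$ up to a constant factor. Differentiating $\phi^{R_n}=H_n\circ\phi$ gives
\[
U_n(\hat f_n(x))=\frac{\hat f_n'(x)}{\phi'(S_n^{-1}(x))}=k_n\,\frac{\hat f'_n(x)}{x}\,(1+O(\rho^n))
\]
for a constant $k_n$. By $C^2$-convergence, $\hat f_n'(x)/x=2u_n(f_n^*(x))+O(\rho^n)$. So $U_n=2k_nu_n(1+O(\rho^n))$ on $S_n(T^n)$. The same holds on $S_n(I_n)$, because $\log|U_n|$ is uniformly Lipschitz. This proves the asymptotic formula.

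For $i<R_n$, the map $G^i\circ\Phi_n^{-1}$ is a composition of $O(n)$ of the maps $G_k$ and $\Theta_k^{-1}$. So its $C^r$-norm is at most $Q_n$. Then \eqref{eq.coboundary} gives $\|\log|\partial_y\hat g_n|\|_{r-1}\le Q_n$, and hence $\|\partial_y\hat g_n\|_{r-1}\le Q_nb^{R_n}$.
\end{proof}

\begin{proof}[Proof of Theorem C ii)]
Passing from $G$ to $F$ changes all quantities by bounded factors, so we work with $G$. We may assume that $m$ is large. Transversality follows from $E^{v,n}=\ker d\xi_n$.

Write $Q_k^{\pm1}$ for a number between $1/Q_k$ and $Q_k$. Let $p\in\cU^k$, $q:=G^{R_k}(p)$ and $j\le R_k$. By \eqref{eq.jac} and the block decomposition in Lemma \ref{lem.growth}, every segment of length $j$ of the orbit from $p$ to $q$ has Jacobian $b^jQ_k^{\pm1}$.

Next, $|\partial_x(y\circ G^{R_k})|=|\Jac\Phi_k|\ge1/Q_k$ at $p$. With Lemma \ref{lem.growth}, this gives
\begin{equation}\label{eq.neutral}
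\|DG^j|_{E^h_p}\|=Q_k^{\pm1},\qquad|d(y\circ G^j)(G^{-j}(q))|=Q_k^{\pm1}.
\end{equation}
An invertible linear map $B$ of the plane satisfies $\|B^{-1}|_{\ker dy}\|=|dy\circ B|/|\det B|$. Also, $E^{v,k}_p=DG^{-R_k}(E^h_q)$. Hence
\[
\|DG^{-j}|_{E^h_q}\|=b^{-j}Q_k^{\pm1},\qquad\|DG^j|_{E_p^{v,k}}\|=b^jQ_k^{\pm1}.
\]

Given $m\le R_n$, let $k\le n$ be least with $R_k\ge4m$, or let $k=n$ if there is none. Then $Q_k=e^{o(m)}$. Since $G^{R_n}(\cU^n)\subset G^{R_k}(\cU^k)$, the backward estimate follows. If $k<n$, then by Theorem B ii), the angle between $E^{v,n}$ and $E^{v,k}$ is $O(b^{R_k/2})=O(b^{2m})$. The forward estimate follows from this and Lemma \ref{lem.growth}. The same argument applies to $E$.

Finally, take $k$ least with $R_k\ge4m$, and let $p:=G^{-R_k}(v_0)$. The first coordinate of $\Phi_k(p)$ is $y(v_0)=c$. So $|\partial_xg_k|\le b^{R_k/2}$ at this point, by Theorem B i). Hence $E':=DG^{R_k}(E^h_p)$ makes an angle at most $Q_kb^{2m}$ with $E$. By \eqref{eq.neutral}, $\|DG^{-m}|_{E'}\|=Q_k^{\pm1}$, while $\|D_{v_0}G^{-m}\|\le Q_kb^{-m}$. Therefore $\|DG^{-m}|_E\|=e^{o(m)}$.
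\end{proof}

\section{A Degenerate Example}\label{sec.example}

To prove Theorem D, we run the construction of Section \ref{sec.model} in reverse: we fix the model and correct the diffeomorphism. Periods and renormalizations of $1-ax^4$ are defined as for unimodal maps.

\subsection{The quartic model}
By the intermediate value theorem for kneading sequences \cite{MT}, for every $N$ there is an infinitely renormalizable map $\phi(x)=1-ax^4$ with $R_n=N^n$ such that each renormalization $\hat f_n$ has its cycle ordered as
\[
T_2<T_3<\dots<T_{N-1}<T_0<T_1.
\]
Write $\hat f_n(x)=h_n(x^4)$. Then $h_n(0)=1$ and $-1<h_n(1)<0$.

\begin{lem}\label{lem.quartic}
Let $\epsilon>0$. If $N$ is large, then every $h_n$ is $\epsilon$-close to $t\mapsto1-2t$ in $C^2([-1,2])$, and $|\hat f_n^N(0)|<\epsilon$.
\end{lem}

\begin{proof}
Fix a large $\Gamma$. We show by induction that $h_n^{-1}$, which has non-negative Schwarzian derivative, extends diffeomorphically to $(-\Gamma,\Gamma)$. Assume this for $n$. By the Koebe principle, $h_n$ is $O(1/\Gamma)$-close in $C^2$ to $1-a't$, where $a':=1-h_n(1)\in(1,2)$.

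Two consecutive points among $c_2<\dots<c_{N-1}$ are $O(1/N)$-close, while $1-a'x^4-x\ge2-a'$ on $[-1,0]$. So $2-a'=O(1/N+1/\Gamma)$. The intervals $T_1,\dots,T_{N-2}$ lie in $\{\hat f_n<0\}$, where $|\hat f_n'|\ge4$. Hence $|c_N|^4\le|T_1|\le4^{2-N}$, and $|c_N|<1/\Gamma$ for large $N$.

The inverse branches $\pm(h_n^{-1})^{1/4}$ of $\hat f_n$ map $(-2,1)$ diffeomorphically into $\pm(0,2)$. Up to affine maps, $h_{n+1}^{-1}$ consists of $N-2$ negative branches, then the positive branch, then $h_n^{-1}$. So it extends to $(-1,1)$ in the coordinate of depth $n$. After rescaling by $1/c_N$, this interval contains $(-\Gamma,\Gamma)$.
\end{proof}

Fix a small $\epsilon$ and a corresponding $N$. The extension just found gives the distortion bound of Proposition \ref{prop.bounds} iii). The rest of Steps 2 and 3 of that proof apply unchanged. So its conclusions hold for $\phi$, with $L_n=C_*^n$.

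Choose an interval $I\supset[-1,1]$ with $\phi(I)\Subset I$, and let $J:=[-2,2]$ and $y_0:=0$. Define $I_n(\tau)$ and $H_n$ as in Step 1 of Section \ref{sec.model}, with $\phi_n=\phi$. Below, the sequences $Q_n=\exp(O((n+1)^C))$ do not depend on $b$. For small $b$, they are dominated by any fixed negative power of $b^{R_n}$, for all $n\ge0$.

\subsection{The diffeomorphism}
We construct maps $F^{(n)}=(g^{(n)}(x)-by,x)$, starting from $g^{(0)}=\phi$. Suppose that the return of $F^{(n)}$ in the chart $\Phi_n$ has profile $\phi^{R_n}$. Step 2 of Section \ref{sec.model} gives a chart with inverse $\Phi_{n+1}^{-1}=(u(x,y),y)$ on $I_{n+1}(2)\times J$. It also gives a return $(\tilde g,x)$ with $|\tilde g-\phi^{R_{n+1}}|\le Q_nb^{R_n}$. Define
\[
\Delta_n(x):=\chi(x)\big[u(\phi^{R_{n+1}}(x),x)-u(\tilde g(x,0),x)\big],\qquad g^{(n+1)}:=g^{(n)}+\Delta_n.
\]

On $\Phi_k^{-1}(I_k(2)\times J)$, none of $x_0,\dots,x_{R_k-2}$ lies in $I_k(2)$. This follows by induction on $k$ from the separation of the intervals $f_{k-1}^j(W)$. So the correction changes none of the charts $\Phi_k$, $k\le n+1$. It changes only the last iterate of each return:
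\[
(F^{(n+1)})^{R_{n+1}}\circ\Phi_{n+1}^{-1}(x,y)=\big(u(\tilde g(x,y),x)+\Delta_n(x),\,x\big).
\]
Setting $y=0$, we see that the new return has profile $\phi^{R_{n+1}}$ on $I_{n+1}$. The Jacobian is still $b$, so \eqref{eq.thin} holds with $\beta=b$.

We have $\|\Delta_n\|_0\le Q_nb^{R_n}$. All maps and inverses used in this step have $C^1$-norm at most $(P_0\cdots P_{n+1})^C$. So for every $t$, estimate \eqref{eq.tame} bounds the $C^t$-norms of the returns, of the charts and of $\Delta_n$ by a sequence $Q_n$. Thus the induction continues, and $g^{(n)}$ converges in $C^\infty$ to a function $g$.

Let $F:=(g(x)-by,x)$. It has the same charts $\Phi_n$, and the nested periodic domains $\cU^n$. Formula \eqref{eq.chart} holds, and $\sup_n\|\xi_n-x\|_2\to0$ as $b\to0$. The corrections made after step $n$ have total size at most $Q_nb^{R_n}$. So by interpolation, the rescaled returns $(\hat g_n,x)$ of $F$ satisfy
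\begin{equation}\label{eq.quarticclose}
\|\hat g_n(x,y)-\hat f_n(x)\|_2\le b^{0.9R_n}\qquad\text{for all }n\ge0.
\end{equation}
This is Theorem D ii). The proof of Theorem C ii) also applies to $F$.

\subsection{The returns are H\'enon-like}
Fix $n$, and write $\sigma:=b^{R_n}$ and $e:=-\partial_y\hat g_n$. By \eqref{eq.jacchart}, \eqref{eq.coboundary} and Lemma \ref{lem.quartic}, we have
\begin{equation}\label{eq.e}
\|e/\sigma-1\|_1=O(\epsilon).
\end{equation}

Consider the orbit of $\Phi_{n+1}^{-1}(0,0)$. In the rescaled coordinate of depth $n$, it gives points $z_j$, $|j|\le N$, with $z_{j+1}=\hat g_n(z_j,z_{j-1})$ and $z_{-N}=z_0=0$. Let $d_j$ be the derivative of $z_j$ with respect to $z_0$, with $z_{-N}$ held fixed. Let $k_j$ and $e_j$ be the values of $\partial_x\hat g_n$ and $e$ at $(z_j,z_{j-1})$. Then
\[
d_{j+1}=k_jd_j-e_jd_{j-1},\qquad d_{-N}=0,\qquad d_0=1,\qquad d_N=\partial_x\hat g_{n+1}(0,0)=O(\sigma^{1.8}).
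\]
The last bound is \eqref{eq.quarticclose} at depth $n+1$. For $0<|j|<N$, we have $|k_j|\ge4$. Solving the recursion from the left and from the right gives
\[
d_{-1}=\frac{1+O(\sigma)}{k_{-1}},\qquad d_1=\frac{e_1}{k_1}+O(\sigma^{1.8}).
\]
By Lemma \ref{lem.quartic}, we have $k_1=-8+O(\epsilon)$ and $k_{-1}=8\cdot2^{-3/4}+O(\epsilon)$. Now $k_0=d_1+e_0d_{-1}$. By \eqref{eq.e}, $\partial_x\hat g_n(0,y)$ varies by only $O(\epsilon\sigma)$ as $y$ ranges over $S_n(J_n)$. So for all such $y$,
\begin{equation}\label{eq.tilt}
\partial_x\hat g_n(0,y)=\sigma\Big(\frac{2^{3/4}-1}{8}+O(\epsilon)\Big)\ge\frac{\sigma}{20}.
\end{equation}

Let $z$ be a critical point of $\hat g_n(\cdot,y)$. One exists because $\hat f_n'$ has opposite signs at the ends of the domain. By \eqref{eq.quarticclose}, $|z|\le\sigma^{0.3}$. So $\partial_x\hat g_n-\hat f_n'$ varies by at most $\sigma^{1.2}$ between $0$ and $z$. Then \eqref{eq.tilt} gives $|\hat f_n'(z)|\ge\sigma/30$, and hence $|z|\ge\sigma^{1/3}/C$. Since $\hat f_n''(x)\le-20x^2$, for every $x\ne z$ we get
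\[
-\frac{\partial_x\hat g_n(x,y)}{x-z}\ge\frac{20}3(x^2+xz+z^2)-\sigma^{0.9}\ge4z^2\ge\frac{\sigma^{2/3}}{C}.
\]
Thus $z$ is the only critical point, and it is non-degenerate. So the return is H\'enon-like. Its other bounds are of size $Q_n$, and therefore $K_n\le Cb^{-2R_n/3}$.

\subsection{No return satisfies the criterion}
Suppose that $F$ satisfies \eqref{eq.criterion} in some chart. Denote the objects given by Theorems A--C with primes. By Lemma \ref{lem.growth} and \eqref{eq.neutral}, the derivative of $F$ along any part of an orbit from $\cU'^n$ to its first return has norm at least $1/Q_n$.

On the other hand, Theorem C ii) and Lemma \ref{lem.growth} at the point $v_0$ of the example give
\[
\|D_{F^{-m}(v_0)}F^{2m}\|\le b^me^{o(m)}.
\]
So $F^{-i_n}(v_0)\in\cU'^n$ for some integer $i_n$ with $|i_n|=O(\log Q_n)$. Since $i_{n+1}\equiv i_n\pmod{R_n}$, this sequence is eventually constant. Hence $v_0$ lies on the orbit of $v_0'$.

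By \eqref{eq.chart} and Theorem B iii), the product
\[
\|D_vF^{R_n}\|\cdot\dist(F^{R_n}(v),v)
\]
is bounded in $n$ for $v=v_0'$, and hence for $v=v_0$. But for the quartic model $|H_n'|\asymp|T^n|^{-3}$, while $\dist(F^{R_n}(v_0),v_0)\asymp|T^n|$. So the product is unbounded, a contradiction.

Therefore $K_n\ge b^{-\delta R_n}$ for all $n$, and the conclusion of Theorem A fails. This completes the proof of Theorem D.\qed

\appendix

\section{Elementary $C^r$-Estimates}\label{sec.app}

Consider maps defined on intervals or rectangles whose sides have length between $1/M$ and $M$, where $M\ge2$. The following standard estimates are in \cite[Appendix A]{Ho}. The dependence on $M$ comes from rescaling, and $C$ depends only on the exponents. For $0\le s\le t$,
\[
\|u\|_s\le M^C\|u\|_0^{1-s/t}\|u\|_t^{s/t},\qquad\|uv\|_t\le M^C\|u\|_t\|v\|_t.
\]
We refer to the first inequality as \emph{interpolation}. If $t\ge1$ and $\|v\|_1\le M$, then
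\begin{equation}\label{eq.tame}
\|u\circ v\|_t\le M^C\big(\|u\|_t+\|u\|_1\|v\|_t\big),\qquad\|v^{-1}\|_t\le M^C\|v\|_t.
\end{equation}
In the second inequality, $v^{-1}$ is taken on an interval or rectangle on which $\|v^{-1}\|_1\le M$.

\begin{lem}\label{lem.perturb}
Let $f$ be $M$-bounded in $C^t$, $2<t<3$, with $\dist(c,\partial I)\ge1/M$. If $\|\tilde f-f\|_2\le M^{-C}$ for a large $C=C(t)$, then $\tilde f$ has a single critical point $\tilde c$. Moreover, $|\tilde c-c|\le M\|\tilde f-f\|_1$ and $|\tilde f'(x)|\ge|x-\tilde c|/4M$.
\end{lem}

\begin{proof}
We have $|f''|\ge1/2M$ within distance $d:=(2M^2)^{-1/(t-2)}$ of $c$. So $|\tilde f''|\ge1/4M$ there, and $\tilde f'$ changes sign. At the other points, $|\tilde f'(x)|\ge|x-c|/M-M^{-C}\ge|x-c|/2M$.
\end{proof}

\end{document}
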